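\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ad}{\mathbf{A}_{\QQ}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Uc}{\mathcal{U}}
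\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}

\title[The Brauer--Manin obstruction over toric bases]{On the frequency of the Brauer--Manin obstruction\\ in families of twists over toric bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The twists of a rationally connected variety or a K3 surface over $\QQ$ by $\mu_m^n$ form a family over a toric base. For every such family we prove that the number of fibres with a Brauer--Manin obstruction to the Hasse principle is zero or asymptotic to $cB^a(\log B)^b(\log\log B)^r$, and likewise for weak approximation and for unobstructed fibres. For rationally connected families over projective space we show that the fibres with non-empty Brauer--Manin set, if there are any, make up a positive proportion of the locally soluble ones. The main tool is a hyperbola method that needs information in only one variable at a time.
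\end{abstract}

\subjclass[2020]{14G12 (11D45, 11N37, 14F22, 14G05)}
\maketitle

\section{Introduction}

How many members of a family of varieties over $\QQ$ have a rational point? For rationally connected varieties and K3 surfaces, conjectures of Colliot-Th\'el\`ene and Skorobogatov predict that a rational point exists whenever the Brauer--Manin set is non-empty (see \cite{CTS}). The question thus has two halves. One has to count the everywhere locally soluble members, and one has to count those among them that have a Brauer--Manin obstruction.

The first half goes back to Serre \cite{Serre}. For a fibration $\pi\colon Y\to X$ it is the subject of conjectures of Loughran and Smeets \cite{LS} and of Loughran, Rome and Sofos \cite{LRS}, which predict the order $B(\log B)^{\rho(X)-1-\Delta(\pi)}$ under certain hypotheses. Among the known cases are generalised Fermat equations, by Koymans, Paterson, Santens and Shute \cite{KPSS}, and systems of conics with monomial coefficients, by Chan, Koymans and Rome \cite{CKR}. Mitankin, Sch\"afer, Schindler and Wilsch \cite{MSSW} have treated fibre products over toric bases, assuming asymptotic formulas for the factors and the convergence of an integral. They name the divergent case and the Brauer--Manin obstruction as the next problems.

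The second half has no comparable conjecture. There are general criteria for an obstruction to be present almost always or almost never, due to Bright, Browning and Loughran \cite{BBL} and Bright \cite{Bright18}, but precise counts have been obtained one family at a time. We mention the work of de la Bret\`eche and Browning \cite{dlBB} and Rome \cite{Rome} on Ch\^atelet surfaces, of Browning and Newton \cite{BN} on norm equations, and of Shaw \cite{Shaw} on diagonal del Pezzo surfaces of degree $2$. The answers are irregular. Among the surfaces $w^2=A_1x_1^6+A_2x_2^6+A_3x_3^6$ with $|A_i|\le B$, the number with an obstruction to the Hasse principle has order $B^{3/2}(\log B)^{-3/8}$, by Gvirtz, Loughran and Nakahara \cite{GLN}. For diagonal quartic surfaces Santens \cite{Santens} found $cB^2(\log B)^{33/8}$. In both cases a thin set dominates, and the proofs depend on a detailed knowledge of the Brauer groups.

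Diagonal equations and norm equations are families of twists of a single variety. In this article we prove an asymptotic formula for all families of this kind, without computing any Brauer group.

\subsection{Families of twists over toric bases}
Let $X$ be a smooth, projective, split toric variety over $\QQ$ of Picard rank $\rho\ge1$, with open orbit $T=\Gm^n$. Let $H$ be the standard height attached to a big and nef divisor class. It is a maximum of monomials in the Cox coordinates \cite{Salberger}.

\begin{construction}\label{constr}
Let $V$ be a smooth, projective, geometrically integral variety over $\QQ$ with an action of $T[m]=\mu_m^n$. For $t\in T(\QQ)$ let $V_t$ be the twist of $V$ whose points are the equivariant maps from $\{x\in T:x^m=t\}$ to $V$. The $V_t$ are the fibres of $(V\times T)/\mu_m^n\to T$, and we let $\pi\colon Y\to X$ be a compactification of this family with $Y$ smooth and projective. We assume:
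\begin{equation}\label{hyp}
\text{$H^1(\overline V,\QQ/\ZZ)=0$, and the groups $\Br V_t/\Br_0V_t$ have bounded exponent.}
\end{equation}
\end{construction}

Condition \eqref{hyp} holds if $V$ is geometrically rationally connected or a K3 surface. Indeed, $\Pic\overline V$ is then a lattice, which bounds the algebraic part. The group $\Br\overline V$ is finite in the first case. In the second, its Galois invariants have bounded order over all forms of $V$, by Orr and Skorobogatov \cite{OS}.

An everywhere locally soluble fibre is of exactly one of three \emph{types}:
\[
\text{I: } V_t(\Ad)^{\Br}=\emptyset,\qquad
\text{II: } \emptyset\ne V_t(\Ad)^{\Br}\ne V_t(\Ad),\qquad
\text{III: } V_t(\Ad)^{\Br}=V_t(\Ad).
\]
Let $N_{\mathrm I}(B)$, $N_{\mathrm{II}}(B)$, $N_{\mathrm{III}}(B)$ count the $t\in T(\QQ)$ with $H(t)\le B$ and $V_t$ of the given type. Put $N_{\mathrm{glob}}=N_{\mathrm{II}}+N_{\mathrm{III}}$ and $N_{\mathrm{loc}}=N_{\mathrm I}+N_{\mathrm{glob}}$.

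\begin{theorem}\label{thm:main}
Let $N$ be one of these five counting functions, and suppose that it is not identically zero. Then there are $c>0$, $a\in\QQ_{>0}$, $b\in\QQ$ and $r\in\ZZ_{\ge0}$ with
\[
N(B)\sim c\,B^a(\log B)^b(\log\log B)^r .
\]
More precisely, for every $A>0$ there is a finite linear combination $P_A(x)$ of functions $x^\beta(\log x)^j$, with $\beta\in\QQ$ and $j\in\ZZ_{\ge0}$, such that
\[
N(B)=B^aP_A(\log B)+O_A\bigl(B^a(\log B)^{-A}\bigr).
\]
\end{theorem}

No thin set is removed, there is no convergence hypothesis, multiple fibres are allowed, and transcendental Brauer classes are included. The exponent $a$ is the value of a linear programme, see \eqref{eq:a}. In this generality we do not obtain closed formulas for $b$, $r$ and $c$. For the main counting function over projective space we can determine all three exponents.

Let $D_1,\dots,D_k$ be the boundary divisors of $X$. The ray of $D_i$ gives a cocharacter of $T$, and hence an action of $\mu_m$ on $V$. Let $Z_i$ be its fixed locus. Let $\delta_i$ be the Haar measure of the set of elements of $\mu_m^n(\overline\QQ)\rtimes\Gal(\overline\QQ/\QQ)$ that stabilise a geometric component of $Z_i$, and put
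\[
\Delta=\sum_{i=1}^k(1-\delta_i).
\]
This is the invariant $\Delta(\pi)$ of \cite{LS}, by Lemma~\ref{lem:delta}. If $V$ is geometrically rationally connected, then all $Z_i$ are non-empty by the holomorphic Lefschetz formula.

\begin{theorem}\label{thm:LS}
Suppose that $-K_X$ is nef and $H$ is the anticanonical height. Suppose that all $Z_i$ are non-empty and that $V_t(\Ad)^{\Br}\ne\emptyset$ for some $t\in T(\QQ)$. Then
\[
N_{\mathrm{glob}}(B)\gg B(\log B)^{\rho-1-\Delta}.
\]
If $X=\PP^n$, then there are constants $0<c_{\mathrm{glob}}\le c_{\mathrm{loc}}$ such that
\[
N_{\mathrm{glob}}(B)\sim c_{\mathrm{glob}}\frac{B}{(\log B)^{\Delta}},\qquad
N_{\mathrm{loc}}(B)\sim c_{\mathrm{loc}}\frac{B}{(\log B)^{\Delta}}.
\]
\end{theorem}

Whenever the Brauer--Manin obstruction is known to be the only one for the fibres, $N_{\mathrm{glob}}$ counts the fibres with a rational point and $N_{\mathrm I}$ counts the failures of the Hasse principle. Theorem~\ref{thm:LS} then proves the Loughran--Smeets prediction for rational points rather than for adelic ones. Such unconditional cases are given in \S\ref{sec:examples}. Our theorems do not contain the main theorem of \cite{MSSW}, in which the factors need not be families of twists.

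\subsection{The hyperbola method}
The hyperbola methods of Blomer and Br\"udern \cite{BB}, Pieropan and Schindler \cite{PS}, Santens \cite{Santens} and \cite{MSSW} start from sums over boxes with a known main term of product shape. For a general $V$ no such main term is available. Our version, Theorem~\ref{thm:hyp}, asks only that sums over one variable, with the others frozen, lie very close to a fixed finite-dimensional space of functions. The coefficients may depend on the frozen variables in any way. This replaces the usual analysis of linked variables.

We prove this in \S\ref{sec:hyp}. In \S\ref{sec:frob} we estimate sums of frobenian multiplicative functions, in the sense of Loughran and Matthiesen \cite{LM}, with large conductor. The key input there is the averaged Chebotarev theorem of Lemke Oliver and Smith \cite{LOS}. In \S\ref{sec:twist} we show that the type of a twist depends on each single variable in a frobenian way, through a field of bounded degree. The two theorems are proved in \S\ref{sec:toric}.

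\subsection{Notation and conventions}
For $w\in\NN^s$ we put $\pr w=w_1\cdots w_s$, and for $t\in\RR_{\ge0}^s$ we put $|t|_1=\sum t_j$. Cohomology is \'etale, $\Br_0$ is the image of $\Br\QQ$, and $G^\vee=\operatorname{Hom}(G,\QQ/\ZZ)$. We write $\mathrm e(x)=e^{2\pi ix}$. The letter $L$ is a large parameter. Implied constants may depend on all fixed data, including $A$ and $\eps$. They are ineffective, since we use Siegel's theorem.

\section{The hyperbola method}\label{sec:hyp}

A \emph{log-monomial} is a function $x^\beta(\log x)^j$ with $\beta\in\QQ$ and $j\in\ZZ_{\ge0}$. For $D\in\NN$ let $\Fc_D$ be the span of those with $\beta\in D^{-1}\ZZ$, $|\beta|\le D$ and $j\le D$. This space is finite-dimensional and stable under dilations of $x$. For a bounded function $g$ on an interval $I$ we use the seminorm
\[
\dist_D(g;I)=\inf_{P\in\Fc_D}\sup_{x\in I}|g(x)-P(x)|.
\]

\begin{definition}\label{def:regular}
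A function $F\colon\NN^s\to[0,1]$ is \emph{regular} in its first variable if for every $A$ there is $D$ such that, for large $L$,
\[
\sum_{\substack{w\in\NN^{s-1}\\ \max w_j\le e^L}}\frac1{\pr w}\,
\dist_D\Bigl(x\mapsto e^{-x}\sum_{z\le e^x}F(z,w);\,[L^{1/3},L]\Bigr)\ll L^{-A}.
\]
It is \emph{regular} if the same holds for each of its variables.
\end{definition}

\begin{theorem}\label{thm:hyp}
Let $H(z)=\max_i c_i\prod_jz_j^{\varpi_{ij}}$, a finite maximum with $c_i>0$ and $\varpi_{ij}\ge0$. Suppose that
\[
\Pc=\Bigl\{t\in\RR^s_{\ge0}:\sum_j\varpi_{ij}t_j\le1\text{ for all }i\Bigr\}
\]
is bounded, and put $a=\max_{\Pc}|t|_1$. If $F$ is regular, then for every $A$ there are $D$ and $P\in\Fc_D$ such that
\[
\sum_{H(z)\le B}F(z)=B^aP(\log B)+O\bigl(B^a(\log B)^{-A}\bigr).
\]
\end{theorem}

\subsection{Integrals over moving polytopes}

\begin{lemma}\label{lem:polytope}
Fix a real matrix $\mathsf M$, a vector $\mathsf p$, and a product $\phi(t)$ of log-monomials in $t_1,\dots,t_s$. For every $A$ there is $D$ with the following property. Let $\mathsf q\ll L^{1/2}$ be a vector such that $Q(x)=\{t:\mathsf Mt\le x\mathsf p+\mathsf q\}$ is a bounded subset of $[L^{1/2},\infty)^s$ for all $x$. Then
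\[
\dist_D\Bigl(x\mapsto\int_{Q(x)}\phi(t)\,dt;\,[L,4L]\Bigr)\ll L^{-A}.
\]
\end{lemma}

\begin{proof}
Rescale $t$, $x$ and $\mathsf q$ by $L^{1/2}$. This turns $\phi$ into a combination of similar functions with coefficients $\ll L^{O(1)}$. So we may assume that $\mathsf q\ll1$ and $Q(x)\subset[1,\infty)^s$. We must then expand the integral in log-monomials as $x\to\infty$, to any order, uniformly in $\mathsf q$.

Each invertible $s\times s$ submatrix of $\mathsf M$ determines a candidate vertex, which is an affine function of $x$. The slack of any inequality at this point is affine in $x$, with bounded constant term and with slope independent of $\mathsf q$. Hence there is $x_0$, independent of $\mathsf q$, such that all slacks have constant sign for $x\ge x_0$. The combinatorial type of $Q(x)$ is constant in this range.

Put $y=x-x_0$. Barycentric subdivision cuts $Q(x)$, if it has interior, into $O(1)$ simplices with vertices $yv_i+w_i$, $0\le i\le s$. Here the $v_i\in\RR_{\ge0}^s$ lie in a finite set independent of $\mathsf q$, and $1\le w_{ij}\ll1$. The volume of each simplex is a polynomial in $y$ with bounded coefficients. By symmetry it remains to expand
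\[
J(y)=\int\phi\Bigl(\sum_i\lambda_i(yv_i+w_i)\Bigr)d\lambda,
\]
taken over the part of the standard simplex where $\lambda_0$ is the largest coordinate.

We use the classical decomposition into sectors. Put $\nu_0=1/y$ and $\nu_i=\lambda_i/\lambda_0$ for $i\ge1$. The $j$-th argument of $\phi$ is
\[
t_j=\frac{\lambda_0}{\nu_0}\Bigl(v_{0j}+\sum_{i\ge1}\nu_iv_{ij}+\nu_0w_{0j}+\nu_0\sum_{i\ge1}\nu_iw_{ij}\Bigr).
\]
Divide $[0,1]^{s+1}$ according to the order of $\nu_0,\dots,\nu_s$. On each piece write these numbers, in decreasing order, as $\theta_0,\theta_0\theta_1,\dots,\theta_0\cdots\theta_s$ with $\theta\in[0,1]^{s+1}$. The bracket is then a monomial dividing $\nu_0$, times a polynomial with bounded non-negative coefficients and constant term $\gg1$.

Let $\eta$ be smooth on $[0,1]$, equal to $1$ near $0$ and to $0$ near $1$. Then the Mellin transform $\widetilde J(z)$ of $\eta(\nu_0)J(1/\nu_0)$ is a finite sum of integrals
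\[
\int_{[0,1]^{s+1}}g(\theta)\prod_i\theta_i^{\alpha_i+\epsilon_iz}(\log\theta_i)^{k_i}\,d\theta .
\]
Here $\alpha_i\in\QQ$ and $k_i$ lie in fixed finite sets, $\epsilon_i\in\{0,1\}$, and $\alpha_i\ge0$ if $\epsilon_i=0$. The function $g$ is smooth, with each derivative bounded uniformly in $\mathsf q$. Integration by parts continues $\widetilde J$ meromorphically. Its poles are rational, of bounded denominator and order, and away from them it is uniformly bounded in vertical strips.

The function $(y\partial_y)^2J$ is a sum of integrals like $J$ with an extra polynomial factor in $\lambda$, so the same bounds hold for $z^2\widetilde J(z)$. Mellin inversion and a shift of the contour give an expansion of $J$ with uniformly bounded coefficients and remainder. Finally we re-expand in $x=y+x_0$.
\end{proof}

\subsection{Reduction to an integral}

\begin{proposition}\label{prop:block}
In the setting of Theorem~\ref{thm:hyp} put $g(x)=e^{-ax}\sum_{H(z)\le e^x}F(z)$. For every $A$ there is $D$ with $\dist_D(g;[L,4L])\ll L^{-A}$.
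\end{proposition}

\begin{proof}
Let $x\in[L,4L]$. There is a constant $C\ge2$ such that $H(z)\le e^x$ implies $\log z_j\le CL-1$. Sort the $z$ according to the set $I$ of $j$ with $\log z_j>L^{1/2}$. The case $I=\emptyset$ is negligible. Otherwise fix $z'=(z_j)_{j\notin I}$, and for $t\in[L^{1/2},CL]^I$ put
\[
S(t)=e^{-|t|_1}\sum_{z_j\le e^{t_j}\ (j\in I)}F(z).
\]
Put $A_1=A+s$ and $A_2=A+s(1+A_1)$. By regularity there is $D_1$ such that, in each variable separately, $S$ is within $\epsilon(z')$ of $\Fc_{D_1}$, where
\[
\sum_{z'}\epsilon(z')/\pr{z'}\ll L^{-A_2}.
\]

Choose interpolation nodes for $\Fc_{D_1}$ in $[L^{1/2},CL]$ that maximise the absolute value of the interpolation determinant. By Cramer's rule the Lagrange functions are bounded by $1$. Interpolation is therefore a projection onto $\Fc_{D_1}$ of norm at most $\dim\Fc_{D_1}$. Applying it in each variable in turn gives $P\in\Fc_{D_1}^{\otimes I}$ with
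\[
P\ll1,\qquad S-P\ll\epsilon(z')\qquad\text{on }[L^{1/2},CL]^I .
\]
Put $P^*=\prod_{j\in I}(1+\partial_j)P$. By dilation invariance and equivalence of norms on dyadic boxes, $P^*\ll1$ on the same set, and its coefficients are $\ll L^{O(1)}$.

Let $R(x)$ be the polytope of those $t\in[L^{1/2},\infty)^I$ with $H(e^t,z')\le e^x$. Cover it by a grid of cubes of side $\eta=L^{-A_1}$. On each cube $K$ we have $e^{|t|_1}\ll e^{ax}/\pr{z'}$, so inclusion--exclusion gives
\[
\sum_{(\log z_j)_{j\in I}\in K}F(z)=\int_Ke^{|t|_1}P^*(t)\,dt+O\bigl(\epsilon(z')e^{ax}/\pr{z'}\bigr).
\]
There are $O((L/\eta)^{|I|})$ cubes, and $O((L/\eta)^{|I|-1})$ of them meet the boundary of $R(x)$. On each of the latter, the sum and the integral are $O(\eta^{|I|}e^{ax}/\pr{z'})$. After summing over $z'$ and $I$ we get
\[
g(x)=\sum_{I,z'}\int_{R(x)}e^{|t|_1-ax}P^*(t)\,dt+O(L^{-A}).
\]

The integral equals $\int_\RR e^{-h}J(x,h)\,dh$, where $J(x,h)$ is the integral of $P^*$ over $R(x)\cap\{|t|_1\ge ax-h\}$. We have $J\ll L^s$, and $J=0$ for $h<\log\pr{z'}-O(1)$. So we may restrict to $|h-\log\pr{z'}|\le L^{1/2}$. Since $\log\pr{z'}\ll L^{1/2}$, Lemma~\ref{lem:polytope} gives $D$ with $\dist_D(J(\cdot,h);[L,4L])\ll L^{-A-s}$. Integrating over $h$ and using $\sum1/\pr{z'}\ll L^s$ completes the proof.
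\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
For $L$ a power of $2$ choose $P_L\in\Fc_D$ with $g-P_L\ll L^{-A}$ on $[L,4L]$. Then $P_{2L}-P_L\ll L^{-A}$ on $[2L,4L]$. Hence the coefficient of $x^\beta(\log x)^j$ in this difference is $O(L^{-A-\beta}(\log L)^D)$. If $\beta>-A$, the corresponding coefficient of $P_L$ converges at this rate. If $\beta\le-A$, it is $O(L^{-A-\beta}(\log L)^{D+1})$. Let $P$ be the sum of the limiting terms with $\beta>-A$. Then $g(x)-P(x)\ll x^{1-A}$, and $A$ is arbitrary.
\end{proof}

\section{Sums of frobenian functions}\label{sec:frob}

Fix $d\ge2$. We use the following case of a theorem of Lemke Oliver and Smith \cite[\S1.2]{LOS}, namely their bound for the number of $\epsilon$-bad extensions of $\QQ$ with $\epsilon=1/(4d)$.

\begin{theorem}[Lemke Oliver--Smith]\label{thm:LOS}
There are $c>0$ and a set of \emph{bad} Galois number fields of degree at most $d$, containing $O(Q^{1/(2d)})$ fields of absolute discriminant $d_K\le Q$, with the following property. If $K\ne\QQ$ is Galois of degree at most $d$ and not bad, and $\chi$ is a faithful irreducible character of $\Gal(K/\QQ)$, then
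\[
\sum_{p\le y,\ p\nmid d_K}\chi(\Frob_p)\ll y\exp(-c\sqrt{\log y})\qquad\text{for }y\ge(\log d_K)^{2+2d^2}.
\]
\end{theorem}

Let $\mathcal X$ be the set of radicals of the discriminants of the bad fields. As $d_K\ll\operatorname{rad}(d_K)^d$, it has $O(Q^{1/2})$ elements up to $Q$. Fix $A_0>0$. We call $q\in\NN$ \emph{good} if $2^{\omega(q)}\le L^{A_0}$ and $q$ has no divisor in $\mathcal X$ that exceeds $L^{A_0}$. Divisors of good numbers are good.

\begin{lemma}\label{lem:good}
Fix $q_0,s\in\NN$ and $0<\eps\le1/12$.
\begin{enumerate}
\item The sum of $1/\pr w$ over those $w\in\NN^s\cap[1,e^L]^s$ for which $q_0\pr w$ is not good is $O(L^{2s-A_0/3})$.
\item Let $q$ be good with $\log q\ll L$. Let $K/\QQ$ be Galois of degree at most $d$ and unramified outside $q$, and let $f$ be a class function on $\Gal(K/\QQ)$, bounded by $1$, with mean $\kappa$. Put $f(p)=f(\Frob_p)$ for $p\nmid q$ and $f(p)=0$ for $p\mid q$. Then
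\begin{equation}\label{eq:primes}
\sum_{p\le y}(f(p)-\kappa)\ll y\exp(-L^{\eps/4})\qquad\text{for }y\ge\exp(L^\eps).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\sum2^{\omega(q_0\pr w)}/\pr w\ll L^{2s}$. For a given $h\in\mathcal X$, the $w$ with $h\mid q_0\pr w$ contribute $\ll L^ss^{\omega(h)}/h\ll L^sh^{-5/6}$. Now sum over $h>L^{A_0}$.

(ii) The $O(L)$ primes dividing $q$ are harmless. So it is enough to treat a faithful irreducible character of a Galois subfield $K'\ne\QQ$. If $K'$ is not bad, apply Theorem~\ref{thm:LOS}. If it is bad, then $d_{K'}\ll L^{A_0d}$. By Lagarias and Odlyzko \cite{LO} the sum is then $\ll y^\beta+y\exp(-c'\sqrt{\log y})$, where $\beta$ is the exceptional zero of $K'$, if any. By Stark \cite{Stark} this zero comes from a quadratic subfield, and Siegel's theorem gives $1-\beta\gg L^{-\eps/2}$.
\end{proof}

The next lemma is a form of the Selberg--Delange method. We allow values in an algebra, whose nilpotent elements will produce powers of $\log\log B$.

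\begin{lemma}\label{lem:SD}
Fix a finite-dimensional commutative Banach algebra $\mathcal A$ over $\CC$ with $\|1\|=1$. Let $f\colon\NN\to\mathcal A$ be multiplicative and supported on squarefree numbers. Suppose that $\|f(p)\|\le1$, and that \eqref{eq:primes} holds for some $\kappa\in\mathcal A$ with $\|\kappa\|\le1$ and some $0<\eps\le1/12$.
\begin{enumerate}
\item For every $A$ there are $j_0=j_0(A)$ and $c_j\in\mathcal A$ with $c_j\ll L^{2\eps(j+2)}$ such that
\[
e^{-x}\sum_{n\le e^x}f(n)=\sum_{0\le j<j_0}c_jx^{\kappa-1-j}+O(L^{-A})\qquad(L^{1/3}\le x\le L).
\]
If $\kappa=0$, we may take all $c_j=0$.
\item If $\mathcal A=\CC$, $f\ge0$, $\kappa\gg1$ and $\log M\asymp L$, then $\sum_{M<n\le2M}f(n)\gg ML^{\kappa-1-\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $f=\tau_\kappa*g$, where $\tau_\kappa$ has Dirichlet series $\zeta(s)^\kappa$. Then $\|\tau_\kappa(n)\|\le1$, $\|g(n)\|\le2^{\omega(n)}$ and $g(p)=f(p)-\kappa$. Put $y_0=\exp(L^{2\eps})$. We claim that
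\begin{equation}\label{eq:g}
\sum_{n\le y}g(n)\ll yL^{-A-1}\qquad(y_0\le y\le e^L).
\end{equation}
There are $O(y\exp(-L^\eps/2))$ integers $n\le y$ whose largest prime factor is repeated or at most $\exp(L^\eps)$ \cite[Ch.~III.5]{Ten}. These are negligible by Cauchy--Schwarz. For the others, sum over the largest prime factor using \eqref{eq:primes}. This proves \eqref{eq:g}, and with it the case $\kappa=0$.

By \eqref{eq:g}, the terms of the convolution that involve $g(n)$ with $n>y_0$ contribute $O(e^xL^{-A})$. For the rest we use the formula
\[
e^{-y}\sum_{h\le e^y}\tau_z(h)=\sum_{j<j_0}\gamma_j(z)y^{z-1-j}+O(y^{1-j_0}),
\]
which holds with entire functions $\gamma_j$, uniformly for complex $|z|\le2$ \cite[Ch.~II.5]{Ten}. By Cauchy's integral formula it also holds for $z=\kappa$. Insert $y=x-\log n$ and expand in powers of $(\log n)/x\le L^{-1/6}$. The result follows, because $\sum_{n\le y_0}2^{\omega(n)}(\log3n)^j/n\ll L^{2\eps(j+2)}$.

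(ii) Consider the integers $n=n'p$ with $n'\le M^{1/3}$. By \eqref{eq:primes} they contribute $\gg ML^{-1}\sum_{n'\le M^{1/3}}f(n')/n'$. Markov's inequality for $\log n'$ shows that the last sum is at least $\frac12\prod_{p\le M^{1/10}}(1+f(p)/p)$. By \eqref{eq:primes} and partial summation this is $\gg L^{\kappa-\eps}$.
\end{proof}

\section{Twisting in one variable}\label{sec:twist}

In this section $m$ is even, $\ell$ is a power of $m$, and $q_0$ is a multiple of $m$. We let $q$ vary over the multiples of $q_0$, put $R=\ZZ[1/q]$, and let $S$ consist of $\infty$ and the primes dividing $q$. A \emph{form} of a $\ZZ[1/q_0]$-scheme is an $R$-scheme that becomes isomorphic to it over a finite \'etale extension of $R$. If $\mu_m$ acts, the isomorphism is required to be equivariant. All bounds are uniform in $q$ and in the form.

\subsection{Integral models}

\begin{lemma}\label{lem:LW}
Let $\Uc_0$ be smooth and quasi-projective over $\ZZ[1/q_0]$. After replacing $q_0$ by a multiple depending only on $\Uc_0$, $m$ and $\ell$, every form $\Uc$ has the following properties.
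\begin{enumerate}
\item The direct images of all degrees of $\ZZ/m^j\ZZ$ on $\Spec R$ are lisse and commute with base change, for all $j$.
\item Let $\widetilde\Uc\to\Uc$ be a torsor under a finite \'etale commutative $R$-group $G$ killed by $m\ell$. The Galois action on the geometric components of $\widetilde\Uc_\QQ$ is unramified outside $q$. Let $p\nmid q$ have Frobenius $\sigma$, and let $g\in G(\overline\QQ)$. Then the class of $g$ in $H^1(\FF_p,G)=G/(\sigma-1)G$ is the class of the fibre over some point of $\Uc(\FF_p)$ if and only if $g^{-1}\sigma$ fixes one of these components.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\Uc_0$, part (i) follows from generic base change \cite[Finitude, Th.~1.9]{SGA} and d\'evissage. It is \'etale local on the base, so it passes to forms.

By (i), over the maximal ind-finite \'etale extension of $R$ the components of $\Uc$ have geometrically connected fibres, and their $H^1$ injects into that of each geometric fibre. Hence the components of $\widetilde\Uc$ have geometrically connected fibres too. This gives the first claim of (ii), and identifies the geometric components in characteristics $0$ and $p$.

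The class of $g$ occurs if and only if $g^{-1}\sigma$ fixes a point of $\widetilde\Uc(\overline\FF_p)$. Now $g^{-1}\sigma$ is the Frobenius of a twist of $\widetilde\Uc_{\FF_p}$, and a fixed component is a geometrically irreducible $\FF_p$-variety. Geometrically, it is an abelian cover of exponent dividing $m\ell$ of a component of $\Uc_{0,\overline\FF_p}$. For large $p$, such covers are reductions of finitely many covers in characteristic $0$, by (i). So their compactly supported Betti numbers are bounded, and the trace formula with Deligne's bounds \cite{Deligne} gives a point once $p$ is large.
\end{proof}

We use a construction of Edixhoven \cite{Edixhoven}. Let $\Wc$ be smooth and quasi-projective, with a $\mu_m$-action, over a base on which $m$ is invertible. Define $\Wc^+\to\Aff^1$ by
\[
\Wc^+_u(R')=\{\text{equivariant maps }\Spec R'[x]/(x^m-u)\to\Wc\}\qquad(u\in R').
\]
This is the $\mu_m$-fixed scheme of a Weil restriction along a finite flat map. It is therefore quasi-projective and smooth over $\Aff^1$ (see \cite[\S7.6]{BLR} and \cite[\S3]{Edixhoven}). The following properties are immediate.
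\begin{itemize}
\item The restriction $\Wc^\circ$ to $\Gm$ is the family of twists $W_u$ of $\Wc$.
\item Rescaling $x$ gives an action of $\Gm$ on $\Wc^+$ that covers $u\mapsto\lambda^mu$.
\item A fixed point of $\Wc$ gives a $\Gm$-stable section of $\Wc^+\to\Aff^1$. Conversely, the fibre $E=\Wc^+_0$ maps to the fixed locus by evaluation at $x=0$.
\item If $\Wc$ is projective over $R$, if $p\nmid q$ and if $v_p(u)\in\{0,1\}$, then $\Wc_u^+(\ZZ_p)=W_u(\QQ_p)$. Indeed, $\ZZ_p[x]/(x^m-u)$ is a product of discrete valuation rings.
\end{itemize}

For the rest of the section fix a smooth quasi-projective $\ZZ[1/q_0]$-scheme $\Vc$ with a $\mu_m$-action. We assume that its geometric generic fibre $\overline V$ satisfies:
\begin{equation}\label{hyp2}
\text{$\overline V$ is connected, $H^1(\overline V,\ZZ/m\ZZ)=0$, and $\mu_m$ has a fixed point on $\overline V$.}
\end{equation}
Take $q_0$ large enough for Lemma~\ref{lem:LW} to apply to $\Vc$ and $\Vc_0^+$, and let $\Wc$ be a form of $\Vc$.

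\subsection{Invariant classes}
Brauer classes of the fibres extend over a one-dimensional base, as in Harari's fibration method \cite{Harari}. The extensions can have unbounded order as $\Wc$ varies. We get round this by showing that only $\Gm$-invariant classes matter. The idea of moving adelic points by a group action is familiar from Cao's work on invariant Brauer groups \cite{Cao}.

Put $\Lambda=\ZZ[1/m]/\ZZ$ and $\mu=\bigcup_j\mu_{m^j}$. For a smooth $R$-scheme $Z$ we have
\begin{equation}\label{eq:Kunneth}
H^i(\Gm\times Z,\mu)=H^i(Z,\mu)\oplus[u]\cup H^{i-1}(Z,\Lambda),
\end{equation}
where $[u]$ is the Kummer class of the coordinate. Now $H^3(R,\mu)=H^3(\RR,\mu)=0$ by \cite[Thm.~8.6.10]{NSW}. Also $H^2(R,\Lambda)=0$ by \cite[Thm.~10.3.6]{NSW}, since Leopoldt's conjecture is trivial for $\QQ$. Hence $H^3(\mathbb G_{\mathrm m,R},\mu)=0$. For $f\colon\Wc^\circ\to\Gm$ we have $f_*\mu=\mu$ and $R^1f_*\mu=0$, so the Leray spectral sequence gives
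\[
0\to H^2(\Gm,\mu)\to H^2(\Wc^\circ,\mu)\to H^0(\Gm,R^2f_*\mu)\to0 .
\]
Let $\widetilde\Bc\subset H^2(\Wc^\circ,\mu)/H^2(R,\mu)$ consist of the classes whose image on the right comes from $H^0(\Gm,R^2f_*\mu_\ell)$. The last group has bounded order, being a subgroup of $H^2(\overline V,\mu_\ell)$. Thus the classes $b_\psi=[u]\cup\psi$, for $\psi\in H^1(R,\Lambda)$, form a subgroup of $\widetilde\Bc$ of bounded index.

By \eqref{eq:Kunneth}, the pull-back of $b\in\widetilde\Bc$ along the action $\Gm\times\Wc^\circ\to\Wc^\circ$ is
\begin{equation}\label{eq:action}
b+[\lambda]\cup\chi_b,\qquad\chi_b\in H^1(\Wc^\circ,\Lambda)=H^1(\Gm,\Lambda).
\end{equation}
A fixed point gives a stable section over $\overline\QQ$. This is an affine curve, so $b$ vanishes on it, and hence so does $\chi_b$. Therefore $\chi_b\in H^1(R,\Lambda)$. Note that $\chi_{b_\psi}=m\psi$. We put
\[
\Bc=\{b\in\widetilde\Bc:\chi_b=0\},\qquad\Psi=\{b_\psi:m\psi=0\}.
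\]
Then $\Psi$ has bounded index in $\Bc$, and $m\ell$ kills $\Bc$. So we can choose a subgroup $\Bc_1$ of bounded order with $\Bc=\Bc_1+\Psi$.

Let $u\in\QQ^\times$ satisfy $v_p(u)\in\{0,1\}$ for all $p\nmid q$. We consider adelic points
\[
\xi\in\prod_{v\in S}W_u(\QQ_v)\times\prod_{p\nmid q}\Wc_u^+(\ZZ_p),
\]
with the pairing $\langle b,\xi\rangle=\sum_v\inv_vb(\xi_v)$. The group $\Omega=\prod_{p\mid q}\mu_m(\QQ_p)$ acts on them through $\Gm$.

\begin{lemma}\label{lem:govern}
Suppose that $v_p(u)=1$ for at least one $p\nmid q$.
\begin{enumerate}
\item If $\xi$ is orthogonal to $\widetilde\Bc$, then it is orthogonal to $H^2(W_u,\mu_\ell)$.
\item If $\xi$ is orthogonal to $\Bc$, then some $\Omega$-translate of $\xi$ is orthogonal to $\widetilde\Bc$. Whether all translates are depends only on $\Wc$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The monodromy of $R^2f_*\mu_\ell$ factors through $\mu_m\rtimes\pi_1(\Spec R)$. The point $u$ maps $\Gal(\overline\QQ/\QQ)$ onto this group, since inertia at $p$ maps onto $\mu_m$. So the geometric class of any element of $H^2(W_u,\mu_\ell)$ lies in $H^0(\Gm,R^2f_*\mu_\ell)$. Its image in $H^2(\overline W_u,\mu)$ is thus that of some $b\in\widetilde\Bc$. The two classes differ by a constant, because $H^1(\overline W_u,\mu)=0$.

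(ii) By class field theory, $H^1(R,\Lambda)$ is the group of $\Lambda$-valued characters of $\prod_{p\mid q}\ZZ_p^\times$. Such a character is divisible by $m$ if and only if it vanishes on $\Omega$. With a suitable sign convention, \eqref{eq:action} gives
\[
\langle b,\zeta\xi\rangle=\langle b,\xi\rangle+\chi_b(\zeta)\qquad(\zeta\in\Omega).
\]
Let $\Bc'$ be generated by $\Bc$ and all the $b_\psi$. It consists of those $b$ for which $\chi_b$ is divisible by $m$. Hence $\Omega\to(\widetilde\Bc/\Bc')^\vee$ is surjective. The $b_\psi$ are constant on $W_u$, so $\xi$ is orthogonal to $\Bc'$. Its translates therefore realise every character of $\widetilde\Bc/\Bc'$.
\end{proof}

\subsection{The frobenian structure}
For $b\in\Bc$ let $\partial b\in H^1(E,\Lambda)$ be the residue along $E$. Let $p\nmid q$, $v_p(u)=1$ and $\xi_p\in\Wc_u^+(\ZZ_p)$. Then $\xi_p$ meets $E$ transversally at a point $e\in E(\FF_p)$, and functoriality of residues \cite[\S3.7]{CTS} gives
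\begin{equation}\label{eq:residue}
\inv_pb(\xi_p)=\partial b(e)\in H^1(\FF_p,\Lambda)=\Lambda .
\end{equation}
By smoothness every $e\in E(\FF_p)$ occurs. Evaluating classes through torsors on the special fibre in this way follows Bright \cite{Bright15}.

\begin{proposition}\label{prop:frob}
Suppose that $\Vc$ is projective and that each $\Br W_u$ is generated by $\Br_0W_u$ and its $\ell$-torsion. There are an abelian group $G$ of bounded order, a Galois field $K$ of bounded degree, unramified outside $q$, and a class function $\sigma\mapsto\Ec(\sigma)\subset G$ on $\Gal(K/\QQ)$ with the following properties.
\begin{enumerate}
\item For squarefree $u>1$ prime to $q$, the local solubility and the type of $W_u$ are determined by a sumset
\[
\Ec_S(u)+\sum_{p\mid u}\Ec(\Frob_p)\subset G,
\]
where $\Ec_S(u)\subset G$ depends only on the class of $u$ in $\prod_{p\mid q}\ZZ_p^\times/\ZZ_p^{\times m}$.
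\item If $j$ is prime to $|G|\,[K:\QQ]$, then $\Ec(\sigma^j)=\{jg:g\in\Ec(\sigma)\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G=\Bc_1^\vee$. The residues define a $G$-torsor $\widetilde E\to E$. Let $K$ be the splitting field of its geometric components, and let $\Ec(\sigma)$ be the set of $g$ such that $g^{-1}\sigma$ fixes one of them. Since $g$ and $\sigma$ commute, (ii) holds.

Let $\Ec_S(u)$ be the set of characters $b\mapsto\sum_{v\in S}\inv_vb(\xi_v)$, for $\xi_v\in W_u(\QQ_v)$. By $\Gm$-invariance it depends only on the stated class of $u$. At primes $p\nmid qu$ there are local points by Lemma~\ref{lem:LW}, and all invariants vanish. By \eqref{eq:residue} and Lemma~\ref{lem:LW}, the sumset in (i) is therefore the image of $W_u(\Ad)$ in $G$.

So $W_u$ is locally soluble if and only if the sumset is non-empty. By Lemma~\ref{lem:govern} and the Kummer sequence, $W_u(\Ad)^{\Br}\ne\emptyset$ if and only if it contains $0$. Type III occurs if and only if it equals $\{0\}$ and the condition on $\Wc$ in Lemma~\ref{lem:govern}(ii) holds.
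\end{proof}

\section{Families over toric bases}\label{sec:toric}

The group $2\Br\QQ$ is divisible. Hence
\begin{equation}\label{eq:divisible}
\text{a class killed by $h$ modulo constants is a constant plus a $2h$-torsion class.}
\end{equation}
Replacing $m$ by a multiple $m'$, which acts through the power map $\mu_{m'}\to\mu_m$, does not change the twists. By \eqref{hyp} we may thus assume that $m$ is even, and that each $\Br V_t$ is generated by constants and its $m$-torsion.

Let $k=n+\rho$. The Cox torus $\Gm^k\to T$ gives an action of $\mu_m^k$ on $V$, and we write $V_y$ for the twists. By \cite{Salberger}, the points of $T(\QQ)$ correspond one to $2^\rho$ to those $y\in(\ZZ\setminus\{0\})^k$ for which
\begin{equation}\label{eq:coprime}
\{i:p\mid y_i\}\in\mathcal C\quad\text{for every prime }p.
\end{equation}
Here $\mathcal C$ consists of the sets of rays that span a cone. Since our divisor class is big and nef, $H$ is a maximum of monomials in the $|y_i|$ in which every variable occurs. Theorem~\ref{thm:main} is therefore a consequence of the following statement.

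\begin{theorem}\label{thm:cox}
Let $\mu_m^k$ act on $V$, subject to \eqref{hyp}. Let $\mathcal C$ be any family of subsets of $\{1,\dots,k\}$ that is closed under taking subsets and contains the singletons. Let $H$ be a maximum of monomials in the $|y_i|$ in which every variable occurs. Then the number of $y\in(\ZZ\setminus\{0\})^k$ with \eqref{eq:coprime}, $H(y)\le B$ and $V_y$ of a given type is identically zero or satisfies the conclusions of Theorem~\ref{thm:main}.
\end{theorem}

Spread $V$ out to a smooth projective $\Vc$ over $\ZZ[1/q_0]$ with an action of $\mu_m^k$. Each non-zero $\lambda\in\{0,\dots,m-1\}^k$ gives an action of $\mu_m$. We take $q_0$ large enough for \S\ref{sec:twist} to apply, with $\ell=m$, to all those that have a fixed point. There is a unique factorisation
\[
y_i=s_iw_i^m\prod_\lambda u_\lambda^{\lambda_i}
\]
of the following kind. The $s_i$ are $m$-th-power-free integers, of either sign, composed of primes dividing $q_0$. The $w_i$ lie in $\NN$. The $u_\lambda\in\NN$ are squarefree, and coprime to each other and to $q_0$.

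We fix $(s_i)$ and $J=\{\lambda:u_\lambda>1\}$, for which there are finitely many choices. Put $z=((u_\lambda)_{\lambda\in J},(w_i))$. Let $F(z)$ be the indicator function of all these conditions together with \eqref{eq:coprime} and the condition on the type. The height has the shape required in Theorem~\ref{thm:hyp}. Let $\Pc_J$ be its polytope and $a_J=\max_{\Pc_J}|t|_1$, a positive rational number.

\subsection{Regularity}

\begin{proposition}\label{prop:regular}
The function $F$ is regular.
\end{proposition}

\begin{proof}
Freeze all variables but one, and let $q_1$ be $q_0$ times their product. As a function of $w_i$, either $F$ is zero or it is the indicator of coprimality to a divisor of $q_1$. The distance in Definition~\ref{def:regular} is then $O(2^{\omega(q_1)}\exp(-L^{1/3}))$, which suffices.

Now let $u=u_\lambda$ vary. If $\lambda$ has no fixed point, then there are no $\QQ_p$-points for $p\mid u$, and $F=0$. Apart from the type, the conditions on $u$ are either unsatisfiable, or say that $u>1$ is squarefree and prime to a certain $q\mid q_1$. This $q$ is divisible by $q_0$ and by the other $u_{\lambda'}$. Let $\Wc$ be the twist of $\Vc$ by $(s_i\prod_{\lambda'\ne\lambda}u_{\lambda'}^{\lambda'_i})_i$, with $\mu_m$ acting through $\lambda$. It is a form over $\ZZ[1/q]$, and $V_y\cong W_u$. So Proposition~\ref{prop:frob} applies.

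The subsets of $G$ form a finite commutative monoid under addition. Let $\mathcal A$ be its monoid algebra over $\CC$, with the $\ell^1$-norm. Only finitely many such algebras occur. Expand $[\Ec_S(u)]\in\mathcal A$ in the $O(m^{\omega(q)})$ Dirichlet characters $\psi$ that have order dividing $m$ and are unramified outside $q$. For $u>1$ we obtain
\[
F=\sum_\psi\varphi_\psi(f_\psi(u)),\qquad f_\psi(p)=\psi(p)[\Ec(\Frob_p)]\quad(p\nmid q).
\]
Here $f_\psi$ is multiplicative and supported on the squarefree numbers prime to $q$, and $\varphi_\psi$ is a linear form on $\mathcal A$ of norm at most $1$. On primes, $f_\psi$ is a class function for a field $K'$ of degree at most some fixed $d$, unramified outside $q$. Let $\kappa\in\mathcal A$ be its mean.

We claim that the spectrum of $\kappa$ lies in $[K':\QQ]^{-1}\ZZ$. Let $\theta\colon\mathcal A\to\CC$ be an algebra homomorphism. The empty set and the subgroups of $G$ are idempotent, so $\theta$ is $0$ or $1$ on them. If $0\in C\subset G$, then all sufficiently long sums $C+\dots+C$ equal the subgroup $G_C$ generated by $C$. Hence $\theta([g+C])=\theta([\{g\}])\theta([G_C])$. By Proposition~\ref{prop:frob}(ii), it follows that $\theta(f_\psi(\sigma))$ is zero or a root of unity, and that
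\[
\theta(f_\psi(\sigma^j))=\theta(f_\psi(\sigma))^j\qquad\text{for $j\ge1$ prime to }m|G|[K':\QQ].
\]
The sum of these values over $\sigma$ is thus a Galois invariant algebraic integer. This proves the claim.

By the Jordan decomposition, any linear form in $x^{\kappa-1-j}$ lies in a space $\Fc_D$, where $D$ depends only on $j$ and the fixed data. If $q_1$ is good, then $m^{\omega(q)}\le L^{O(A_0)}$. Lemmas~\ref{lem:good}(ii) and~\ref{lem:SD}(i) then make the distance in Definition~\ref{def:regular} smaller than any prescribed negative power of $L$, for suitable $D$. If $q_1$ is not good, we bound the distance by $1$ and use Lemma~\ref{lem:good}(i) with $A_0$ large.
\end{proof}

\subsection{Non-vanishing of the main term}

\begin{proposition}\label{prop:pump}
If $F$ is not identically zero, then
\[
\sum_{H(z)\le B}F(z)\gg B^{a_J}(\log B)^{-|J|-k}.
\]
\end{proposition}

\begin{proof}
Fix $z^0$ with $F(z^0)=1$, and $t\in\Pc_J$ with $|t|_1=a_J$. Put $L=C\log B$ and $M_j=c_0B^{t_j}$, with $C$ large and $c_0>0$ small. We modify the coordinates with $t_j>0$ one after another, using a prime $p_j\in(M_j,2M_j]$, in such a way that $F$ remains $1$. At each stage let $q_1$ be the product of $q_0\pr{z^0}$ and the primes chosen so far.

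A coordinate $w_i$ may be multiplied by any $p_j\nmid q_1$. A coordinate $u_\lambda$ has a prime factor $p^0$, which we replace by $p_j\nmid q_1$. By Proposition~\ref{prop:frob}, applied as in the last proof, $F$ is unchanged if $p_j$ and $p^0$ have the same Frobenius class in the compositum of $K$ and the fields of all the $\psi$. This field has bounded degree, because $\omega(q_1)\ll1$. So if $q_1$ is good for this degree, there are $\gg M_j/L$ choices of $p_j$, by Lemma~\ref{lem:good}(ii). By Lemma~\ref{lem:good}(i) with $A_0$ large, only a negligible proportion of the earlier choices lead to a $q_1$ that is not good.

We end with $\gg\prod_{t_j>0}(M_j/L)$ distinct vectors of height at most $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cox}]
Apply Theorem~\ref{thm:hyp} to each of the finitely many functions $F$. This gives the expansion, with
\begin{equation}\label{eq:a}
a=\max\{a_J: J\text{ occurs for some $y$ of the given type satisfying \eqref{eq:coprime}}\}.
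\end{equation}
Take $A$ large. By Proposition~\ref{prop:pump}, the function $P_A$ has a term that dominates the error. The coefficient of its largest term is positive, since the count is non-negative.
\end{proof}

\subsection{The Loughran--Smeets exponent}

\begin{lemma}\label{lem:delta}
We have $\Delta=\Delta(\pi)$.
\end{lemma}

\begin{proof}
The fibres over $T$ are split. Near the generic point of $D_i$ the base is $\Aff^1\times T'$ for a torus $T'$, with coordinate $u$ on $\Aff^1$. Put $k_0=\QQ(T')$. By definition, $\delta_{D_i}(\pi)$ is the measure of the set of $\gamma\in\Gal(\overline k_0/k_0)$ that fix a geometric component of multiplicity one of the fibre.

Sections of a regular model lie in its smooth locus. Together with Hensel's lemma, this shows that $\gamma$ fixes such a component if and only if the generic fibre has a point over $k'((u))$ for some regular extension $k'$ of the fixed field of $\gamma$. By the model $\Wc^+$, such a point exists if and only if the twist of $Z_i$ by the generic point of $T'$ has a $k'$-point. This holds for some $k'$ exactly when $\gamma$ fixes a geometric component of that twist. Since $\Gal(\overline k_0/k_0)$ maps onto $T'[m]\rtimes\Gal(\overline\QQ/\QQ)$, we get $\delta_{D_i}(\pi)=\delta_i$.
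\end{proof}

The next proposition is a quantitative fibration argument, carried out one Cox coordinate at a time.

\begin{proposition}\label{prop:lower}
Suppose that $V(\Ad)^{\Br}\ne\emptyset$ and that all $Z_i$ are non-empty, and let $q_0$ be sufficiently divisible. Let $\eps>0$ and $L\ll\log2M_i\le L$. Then there are
\[
\gg\prod_{i=1}^kM_iL^{\delta_i-1-\eps}
\]
vectors $y=(s_in_i)_i$ with $V_y(\Ad)^{\Br}\ne\emptyset$. Here the $s_i$ are as above, and the $n_i\in(M_i,2M_i]$ are squarefree, and coprime to each other and to $q_0$.
\end{proposition}

\begin{proof}
\emph{A tower of models.} Put $\Vc_k=\Vc$ and $\Vc_{i-1}=\Vc_i^+$, formed with respect to the $i$-th factor of $\mu_m^k$. Then $\Vc_i$ is smooth over $\Aff^{k-i}$, with coordinates $u_{i+1},\dots,u_k$. The first $i$ factors act on its fibres, and the fibre over $(1,\dots,1)$ is $\Vc$. In particular the $i$-th factor has a fixed point on $\overline V_i$.

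The rest of \eqref{hyp2} follows by descending induction. The open set $\overline V{}_i^\circ$ is connected and dense in $\overline V_{i-1}$. So $H^1(\overline V_{i-1},\ZZ/m\ZZ)$ injects into the $H^1$ of this open set, which is that of $\Gm$. Restriction to a section over $\Aff^1$ shows that it vanishes.

Put $\ell_k=m$ and $\ell_{i-1}=m^2\ell_i$. We choose $q_0$ so that \S\ref{sec:twist} applies to each $\Vc_i$ with $\ell=\ell_i$. We also require Lemma~\ref{lem:LW} to apply to the part of $(\Vc_i)^+_0$ where $u_{i+1}\cdots u_k$ is invertible, and to the fixed loci in $\Vc$.

\emph{Admissible data.} Put $\Gamma_p=\FF_p^\times/\FF_p^{\times m}$. A \emph{datum of level $i$} consists of $y=(s_1n_1,\dots,s_in_i)$ as in the statement, together with a \emph{marking} $\tau_p\in\Gamma_p^{k-i}$ for every $p\mid n_1\cdots n_i$. Its \emph{weight} is $\prod_p|\Gamma_p|^{-(k-i)}$, so the data with a given $y$ have total weight $1$.

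Let $q=q_0n_1\cdots n_i$, and let $\Vc_{i,y}$ be the twist of $\Vc_i$ by $y$ over $\ZZ[1/q]$. The datum is \emph{admissible} if its generic fibre $V_{i,y}$ has an adelic point $\xi$ with three properties:
\begin{itemize}
\item $\xi$ is integral outside $q$;
\item $\xi$ is orthogonal to $H^2(V_{i,y},\mu_{\ell_i})$;
\item for $p\mid n_1\cdots n_i$, the coordinates $u_{i+1},\dots,u_k$ of $\xi_p$ are units of class $\tau_p$.
\end{itemize}
The empty datum is admissible, since $V\subset V_0$. At level $k$, admissibility means that $V_y(\Ad)^{\Br}\ne\emptyset$. We show by induction that the admissible data of level $i$ have total weight $\gg\prod_{j\le i}M_jL^{\delta_j-1-\eps}$.

\emph{Extending a datum.} Take an admissible datum of level $i-1$, with its $y$, $q$ and $\xi$. Let $\Wc$ be the twist of $\Vc_i$ by $y$, so that $\Wc^+=\Vc_{i-1,y}$. We use the notation of \S\ref{sec:twist}, with $u=u_i$.

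Let $\Bc_0\subset\Bc$ be the kernel of $\partial$. Its elements extend to $\Wc^+$ by purity. By \eqref{eq:divisible} and the choice of $\ell_{i-1}$, they are orthogonal to $\xi$, and only the places in $S$ contribute to the pairing. After moving $\xi_v$ slightly for $v\mid q_0\infty$, we may assume that $u(\xi_v)\ne0$ for all $v\in S$. Then
\[
\nu_0(b)=-\sum_{v\in S}\inv_vb(\xi_v)
\]
is a character of $\Bc/\Bc_0$.

Let $E'\subset E$ be the dense open set where $u_{i+1}\cdots u_k$ is invertible. For $p\nmid q$ and $\tau\in\Gamma_p^{k-i}$, let $\Ec_{p,\tau}\subset(\Bc/\Bc_0)^\vee$ be the set of characters $b\mapsto\partial b(e)$, where $e\in E'(\FF_p)$ has coordinates of class $\tau$. Let $n\in(M_i,2M_i]$ be squarefree and prime to $q$, and suppose that
\begin{equation}\label{eq:target}
\nu_0\in\sum_{p\mid n}\Ec_{p,\tau_p}.
\end{equation}
We claim that $n$ and the markings $(\tau_p)_{p\mid n}$ give an admissible datum of level $i$.

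Evaluate \eqref{eq:target} on $\Psi$. By global reciprocity, $(u(\xi_v)/n)_{v\in S}$ is orthogonal to $H^1(R,\ZZ/m\ZZ)$. The Poitou--Tate sequence \cite[Thm.~8.6.10]{NSW} gives $s\in R^\times$ with $sn\in u(\xi_v)\QQ_v^{\times m}$ for all $v\in S$. As $u(\xi_p)$ is a unit for $p\mid q/q_0$, we may take $s$ to be an $m$-th-power-free integer composed of primes dividing $q_0$.

Use the $\Gm$-action to move the $\xi_v$, for $v\in S$, into the fibre $W_{sn}$. At $p\mid n$, lift points of $E'(\FF_p)$ that realise \eqref{eq:target}. At the remaining primes take any integral points. By \eqref{eq:residue}, the resulting adelic point is orthogonal to $\Bc$. By Lemma~\ref{lem:govern}, an $\Omega$-translate of it is orthogonal to $H^2(W_{sn},\mu_{\ell_i})$. The $\Gm$-action preserves $u_{i+1},\dots,u_k$. So $(y,sn)$ is admissible, with the new markings and with the old ones deprived of their first entry. This proves the claim.

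The omitted entries are the classes of $sn$. Hence the new datum determines the old one. The ratio of their weights is
\[
\prod_{p\mid q/q_0}|\Gamma_p|\prod_{p\mid n}|\Gamma_p|^{-(k-i)},\qquad\text{and}\qquad\prod_{p\mid q/q_0}|\Gamma_p|\gg|\Psi|\gg|\Bc/\Bc_0|.
\]

\emph{Counting the extensions.} For $b\in\Bc/\Bc_0$ define a multiplicative function $f_b$, supported on the squarefree numbers prime to $q$, by
\[
f_b(p)=|\Gamma_p|^{-(k-i)}\sum_{\tau:\ \Ec_{p,\tau}\ne\emptyset}\ \frac1{|\Ec_{p,\tau}|}\sum_{\nu\in\Ec_{p,\tau}}\mathrm e(\nu(b)).
\]
The indicator of \eqref{eq:target} is at least the probability that independent uniform elements of the $\Ec_{p,\tau_p}$ add up to $\nu_0$. By orthogonality of characters, the total weight of the extensions, divided by the old weight, is therefore
\begin{equation}\label{eq:characters}
\gg\sum_{b\in\Bc/\Bc_0}\mathrm e(-\nu_0(b))\sum_{M_i<n\le2M_i}f_b(n).
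\end{equation}

Apply Lemma~\ref{lem:LW} to the torsor over $E'$ under $\Bc_1^\vee\times\mu_m^{k-i}$ given by the residues and by the $m$-th roots of the coordinates. It shows that for $b\in\Bc_1$, the function $f_b(p)$ is a class function for a field $K$ of bounded degree, unramified outside $q$. Adding $b_\psi\in\Psi$ to $b$ multiplies $f_b$ by the Dirichlet character of $\psi$. So every $f_b$ comes from a field of bounded degree, and its mean $\kappa_b$ lies in a fixed finite set. Moreover $\kappa_b=0$ unless $\psi$ factors through $\Gal(K/\QQ)$, which leaves $O(1)$ classes $b$.

We have $\kappa_0=\delta_i$. Indeed, $\Ec_{p,\tau}\ne\emptyset$ if and only if the twist of $Z_i$ by $(y,1,\tau)$ has an $\FF_p$-point. This means that the twisted Frobenius fixes a geometric component of $Z_i$. Averaging over $\tau$ averages over the last $k-i$ factors of $\mu_m^k$, and the $i$-th factor acts trivially. Finally, $y$ maps the Galois group onto $\mu_m^{i-1}\rtimes\pi_1(\Spec\ZZ[1/q_0])$, as one sees from inertia at primes dividing $n_1,\dots,n_{i-1}$.

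Clearly $|f_b|\le f_0$. If $\operatorname{Re}\kappa_b=\kappa_0$, then $\partial b$ vanishes on $E'(\FF_p)$ for all $p\nmid q$. Chebotarev's theorem for schemes \cite[Ch.~9]{SerreNX} then gives $\partial b=0$ on $E'$, hence on $E$, so that $b=0$. Thus $\operatorname{Re}\kappa_b\le\delta_i-\eta$ for $b\ne0$, with a fixed $\eta>0$.

By Lemma~\ref{lem:good}(i) with $A_0$ large, we may discard the old data for which $q$ is not good. We may also assume that $\eps<\min(\eta/5,1/12)$. Now apply Lemma~\ref{lem:SD} to \eqref{eq:characters}. The term $b=0$ is $\gg M_iL^{\delta_i-1-\eps}$. The $O(1)$ other terms with $\kappa_b\ne0$ are $O(M_iL^{\delta_i-1-\eta+4\eps})$. There are $L^{O(A_0)}$ remaining terms, and each is $O(M_iL^{-A})$ for every $A$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LS}]
Translation by a point of $T(\QQ)$ changes $H$ by a bounded factor and preserves $\Delta$. So we may assume that $V(\Ad)^{\Br}\ne\emptyset$.

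The linear relations among the ray generators form a subspace of $\RR^k$ of dimension $\rho$, which contains a vector with positive entries. If $(\log M_i)$ lies in this subspace, then every anticanonical monomial takes the value $\prod M_i$ at $(M_i)$. For small $c_0>0$ there are $\gg(\log B)^{\rho-1}$ such vectors with $\prod M_i=c_0B$, with $\log M_i\asymp\log B$, and with pairwise disjoint boxes $\prod(M_i,2M_i]$.

Each $y$ in Proposition~\ref{prop:lower} gives a point of $T(\QQ)$ of height at most $B$, and this point determines the $n_i$. Hence
\[
N_{\mathrm{glob}}(B)\gg B(\log B)^{\rho-1-\Delta-k\eps}\qquad\text{for every }\eps>0 .
\]
Since $r\ge0$ in Theorem~\ref{thm:main}, the bound also holds with $\eps=0$.

For $X=\PP^n$, Loughran and Smeets \cite[Thm.~1.2]{LS} prove that $N_{\mathrm{loc}}(B)\ll B(\log B)^{-\Delta(\pi)}$. With Lemma~\ref{lem:delta}, this forces $(a,b,r)=(1,-\Delta,0)$ for both $N_{\mathrm{glob}}$ and $N_{\mathrm{loc}}$.
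\end{proof}

\subsection{Examples}\label{sec:examples}

\subsubsection*{Diagonal equations}
The hypersurfaces $\sum y_ix_i^d=0$ are the twists of the Fermat hypersurface, and similarly in weighted projective space. Theorem~\ref{thm:cox} therefore covers all smooth diagonal Fano hypersurfaces and diagonal K3 surfaces, with or without coprimality conditions. It turns any known order of magnitude into an asymptotic formula. For instance, together with \cite{GLN} it shows that the number of K3 surfaces $w^2=A_1x_1^6+A_2x_2^6+A_3x_3^6$, with integers $0<|A_i|\le B$, that have a Brauer--Manin obstruction to the Hasse principle is
\[
\sim cB^{3/2}(\log B)^{-3/8}\qquad\text{for some }c>0 .
\]
The factor $(\log\log B)^r$ cannot be dropped from Theorem~\ref{thm:main}. It already occurs for the pair of conics $x_i^2+y_i^2=t_iz_i^2$ over $\PP^1\times\PP^1$ \cite{LRS}.

\subsubsection*{Norm equations}
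Fix a number field $K$ and $d_1,\dots,d_{n-1}\in\NN$, and consider
\[
N_{K_t/\QQ}(x)=t_n,\qquad K_t=K[x_1,\dots,x_{n-1}]/(x_1^{d_1}-t_1,\dots,x_{n-1}^{d_{n-1}}-t_{n-1}).
\]
This is a family of twists. The groups $\mu_{d_i}$ act on the algebra, and the roots of unity of order dividing its degree act by scalars. Take for $V$ an equivariant smooth compactification of the fibre at $t=1$. The equations define torsors under tori, so the Brauer--Manin obstruction is the only one, by Sansuc \cite{Sansuc}.

Hence the number of $t\in T(\QQ)\subset\PP^n(\QQ)$ of anticanonical height at most $B$ for which the equation has a rational solution is $\sim cB(\log B)^{-\Delta}$ with $c>0$. The failures of the Hasse norm principle are counted by Theorem~\ref{thm:main}. The case $n=1$, in which the algebra does not vary, was treated by Browning and Newton \cite{BN}.

\subsubsection*{Embedding problems}
Let $G\to(\ZZ/2\ZZ)^n$ be a surjection of finite $2$-groups with kernel $G_0$, and embed $G$ in $\mathrm{SL}_d$ over $\QQ$. The twist of $\mathrm{SL}_d/G_0$ by $t$ has a rational point if and only if the homomorphism $\Gal(\overline\QQ/\QQ)\to(\ZZ/2\ZZ)^n$ defined by $\sqrt{t_1},\dots,\sqrt{t_n}$ lifts to $G$. These twists are homogeneous spaces with supersolvable stabilisers. So the Brauer--Manin obstruction is the only one, by Harpaz and Wittenberg \cite{HW}.

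For every $G$, the number of $t\in T(\QQ)\subset\PP^n(\QQ)$ of anticanonical height at most $B$ that admit a lift is therefore $\sim cB(\log B)^{-\Delta}$ with $c>0$. They form a positive proportion of those $t$ that admit a lift everywhere locally.

\begin{thebibliography}{99}
\bibitem{BB} V. Blomer and J. Br\"udern, \emph{Counting in hyperbolic spikes: the Diophantine analysis of multihomogeneous diagonal equations}, J. Reine Angew. Math. 737 (2018), 255--300.
\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem{dlBB} R. de la Bret\`eche and T. D. Browning, \emph{Density of Ch\^atelet surfaces failing the Hasse principle}, Proc. Lond. Math. Soc. 108 (2014).
\bibitem{Bright15} M. Bright, \emph{Bad reduction of the Brauer--Manin obstruction}, J. Lond. Math. Soc. 91 (2015).
\bibitem{Bright18} M. Bright, \emph{Obstructions to the Hasse principle in families}, Manuscripta Math. 157 (2018).
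\bibitem{BBL} M. Bright, T. D. Browning and D. Loughran, \emph{Failures of weak approximation in families}, Compos. Math. 152 (2016).
\bibitem{BN} T. D. Browning and R. Newton, \emph{The proportion of failures of the Hasse norm principle}, Mathematika 62 (2016).
\bibitem{Cao} Y. Cao, \emph{Approximation forte pour les vari\'et\'es avec une action d'un groupe lin\'eaire}, Compos. Math. 154 (2018).
\bibitem{CKR} S. Chan, P. Koymans and N. Rome, \emph{Serre's problem for multiple conics}, arXiv:2504.21792.
\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.
\bibitem{SGA} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.
\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{Edixhoven} B. Edixhoven, \emph{N\'eron models and tame ramification}, Compos. Math. 81 (1992), 291--306.
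\bibitem{GLN} D. Gvirtz, D. Loughran and M. Nakahara, \emph{Quantitative arithmetic of diagonal degree $2$ K3 surfaces}, Math. Ann. 384 (2022).
\bibitem{Harari} D. Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. 75 (1994).
\bibitem{HW} Y. Harpaz and O. Wittenberg, \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. 33 (2020).
\bibitem{KPSS} P. Koymans, R. Paterson, T. Santens and A. Shute, \emph{Local solubility of generalised Fermat equations}, arXiv:2501.17619.
\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic number fields, Academic Press, 1977.
\bibitem{LOS} R. J. Lemke Oliver and A. Smith, \emph{Faithful Artin induction and the Chebotarev density theorem}, arXiv:2405.08383.
\bibitem{LM} D. Loughran and L. Matthiesen, \emph{Frobenian multiplicative functions and rational points in fibrations}, arXiv:1904.12845.
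\bibitem{LRS} D. Loughran, N. Rome and E. Sofos, \emph{The leading constant for rational points in families}, arXiv:2210.13559.
\bibitem{LS} D. Loughran and A. Smeets, \emph{Fibrations with few rational points}, Geom. Funct. Anal. 26 (2016), 1449--1482.
\bibitem{MSSW} V. Mitankin, L. Sch\"afer, D. Schindler and F. Wilsch, \emph{On everywhere locally soluble varieties in families over toric bases}, arXiv:2609.01825.
\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem{OS} M. Orr and A. N. Skorobogatov, \emph{Finiteness theorems for K3 surfaces and abelian varieties of CM type}, Compos. Math. 154 (2018), 1571--1592.
\bibitem{PS} M. Pieropan and D. Schindler, \emph{Hyperbola method on toric varieties}, J. \'Ec. polytech. Math. 11 (2024), 107--157.
\bibitem{Rome} N. Rome, \emph{A positive proportion of Hasse principle failures in a family of Ch\^atelet surfaces}, Int. J. Number Theory 15 (2019).
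\bibitem{Salberger} P. Salberger, \emph{Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque 251 (1998), 91--258.
\bibitem{Sansuc} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981).
\bibitem{Santens} T. Santens, \emph{Diagonal quartic surfaces with a Brauer--Manin obstruction}, Compos. Math. 159 (2023).
\bibitem{Serre} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de $\Br_2(\QQ(T_1,\dots,T_n))$}, C. R. Acad. Sci. Paris 311 (1990).
\bibitem{SerreNX} J.-P. Serre, \emph{Lectures on $N_X(p)$}, CRC Press, 2012.
\bibitem{Shaw} H. C. Shaw, \emph{Diagonal del Pezzo surfaces of degree $2$ with a Brauer--Manin obstruction}, arXiv:2405.10693.
\bibitem{Stark} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974).
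\bibitem{Ten} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., Amer. Math. Soc., 2015.
\end{thebibliography}

\end{document}
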